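\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\sph}{\mathbb{S}^2}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\rot}{Rot}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}

\begin{document}

\title[Mean and random exponents of twisted maps]
{On mean and random exponents of strongly twisted maps of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_k$ be an analytic monotone twist of the two-sphere of strength $k.$
We show that the mean metric entropy in the coset $SO(3)f_k$ is
asymptotically equal to the Lyapunov exponent $R(f_k)$ of random
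compositions drawn from that coset:
\[
\int_{SO(3)}h_m(g\circ f_k)\,dg=R(f_k)+O(k^{-\gamma}),\qquad\gamma>0.
\]
This is a nonlinear counterpart of the mean matrix inequalities of
Dedieu--Shub and Rivin. For strong twists it answers a question of
Ledrappier, Shub, Sim\'o and Wilkinson, with the asymptotically optimal
constant $1.$

The result comes from a theorem on individual maps. Let $\Phi$ be any
analytic area- and orientation-preserving diffeomorphism which maps no
latitude onto a latitude. For every large $k,$ the map $f_k\circ\Phi$ is
hyperbolic and Bernoulli off a set of area at most $k^{-\gamma},$ and we
compute its entropy to within $k^{-\gamma}.$ The classical kicked top is a
special case.
\end{abstract}

\maketitle

\section*{Introduction}

Let $m$ be normalized area on the unit sphere $\sph,$ and let $F$ be a smooth
diffeomorphism preserving $m.$ Two numbers are attached to the coset
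$SO(3)F$:
\[
\Lambda(F)=\int_{SO(3)}h_m(g\circ F)\,dg,\qquad
R(F)=\int_{T^1\sph}\log|DF\,v|\,dv.
\]
Both integrals are against the invariant probability measures. By Pesin's
formula \cite{pesin}, the metric entropy $h_m$ is the integral of the top
Lyapunov exponent, so $\Lambda(F)$ is the \emph{mean exponent} of the coset.
The number $R(F)$ is its \emph{random exponent}, the growth rate of the
derivative along compositions of independent random members. It is positive
unless $F$ is an isometry \cite{lssw}. The following questions come from
\cite{bpsw,lssw}.

\begin{question}\label{q1}
Does $R(F)>0$ imply $\Lambda(F)>0$?
\end{question}

\begin{question}\label{q2}
Is $\Lambda(F)\geq C\,R(F)$ for a constant $C>0,$ and can one take $C=1$?
\end{question}

With a matrix in place of $F,$ inequalities of this kind were proved by
Dedieu and Shub \cite{ds}, Avila and Bochi \cite{ab}, Rivin \cite{rivin}, and
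Armentano, Chinta, Sahi and Shub \cite{acss}. The problem for diffeomorphisms
was a principal motive for that work.

Ledrappier, Shub, Sim\'o and Wilkinson \cite{lssw} took twist maps as the test
case. They proved that $\Lambda/R\to0$ as the twist becomes weak, so no
constant works for all $F.$ For strong twists their experiments supported
Question \ref{q2}, and they proved that the two exponents agree
asymptotically once noise is added at each step. Without noise, as far as we
know, no member of their cosets was known to have positive metric entropy.

Here we remove the noise. Let $u\in[-1,1]$ be the height and $\psi$ the
longitude on $\sph,$ and let $\rot_\theta$ be the rotation
$\psi\mapsto\psi+\theta.$ Fix a real analytic function $\omega$ on $[-1,1]$
with $\omega'>0,$ and put
\[
f_k(x)=\rot_{k\omega(u(x))}x.
\]
Let $\mathcal D$ be the group of real analytic diffeomorphisms of $\sph$
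preserving area and orientation.

\begin{theorem}\label{meanthm}
Let $P,Q\in\mathcal D$ and $F_k=P\circ f_k\circ Q.$ There is $\gamma>0$ such
that, as $k\to\infty,$
\[
\Lambda(F_k)=R(F_k)+O(k^{-\gamma}),\qquad R(F_k)=\log k+O(1).
\]
\end{theorem}

So for these maps and large $k$ the answer to Question \ref{q1} is yes, and
the inequality of Question \ref{q2} holds with any given $C<1$ and fails with
any given $C>1.$

We deduce Theorem \ref{meanthm} from a statement which involves no averaging.
A \emph{latitude} is a level set of $u;$ the two poles count as latitudes.
Call $\Phi\in\mathcal D$ \emph{filling} if it maps no latitude onto a
latitude.

\begin{theorem}\label{seathm}
Let $\Phi\in\mathcal D$ be filling. There are $\gamma>0$ and $k_0$ such that
for every $k\geq k_0$ the map $T=f_k\circ\Phi$ has the following properties.
\begin{enumerate}
\item Its entropy satisfies
\[
\Bigl|\,h_m(T)-\log k-\int_{\sph}
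\log\bigl|\omega'(u)\,\partial_\psi(u\circ\Phi)\bigr|\,dm\,\Bigr|
\leq k^{-\gamma}.
\]
\item There is an invariant set of measure at least $1-k^{-\gamma}$ on which
$T$ has nonzero Lyapunov exponents and is Bernoulli.
\end{enumerate}
Moreover, given $P,Q\in\mathcal D,$ there are $\gamma>0$ and $k_0$ such that
for each $k\geq k_0$ both conclusions hold for $\Phi=Q\circ g\circ P,$ for
all $g\in SO(3)$ outside a set of measure at most $k^{-\gamma}.$
\end{theorem}

Some hypothesis on $\Phi$ is needed, as the identity shows. The cosets of
\cite{lssw} are those with $\omega(u)=1+u;$ the parameter used there is
$k/\pi.$ Their members are the classical kicked tops \cite{hks}, whose
exponents have been studied numerically, for example in \cite{ct}.

\begin{corollary}
Let $\omega(u)=1+u,$ and suppose that $g\in SO(3)$ moves the north pole
through an angle $\beta\in(0,\pi).$ Then, for some $\gamma>0,$
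\[
h_m(g\circ f_k)=\log(k\sin\beta)-1+O(k^{-\gamma}),\quad
\Lambda(f_k)=\log(2k)-2+O(k^{-\gamma}).
\]
\end{corollary}
\begin{proof}
The map $g\circ f_k$ is conjugate to $f_k\circ g,$ and $g$ is filling. The
function $\partial_\psi(u\circ g)$ is $\sin\beta$ times a unit linear
coordinate, which is uniformly distributed in $[-1,1].$ The second formula
follows from Theorem \ref{meanthm} and \eqref{Rform} below.
\end{proof}

The closest earlier work concerns the standard map of the torus. Positive
exponents were obtained there after adding noise \cite{bxy} or after
perturbing the map \cite{bt}. Recently OpenAI \cite{openai} proved that the
standard map itself has positive metric entropy for all large parameters; see
also \cite{slij}. The proof in \cite{openai} is by contradiction, and gives no
lower bound for the entropy or for the area of the chaotic set.

We owe several ideas to \cite{openai}. These are the use of the shortfall
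from maximal growth, the division of the problem into a product estimate and
a cancellation estimate, and the method of proving the latter by matching
forward and backward scales and iterating a covering argument. Two
ingredients are new. A stopping time recursion replaces the multiscale limit
of \cite{openai} and gives the quantitative conclusions. And the analysis of
the particular function $\sin$ is replaced by a rigidity argument which uses
the \emph{sign} of the twist and applies to every filling $\Phi.$ No result
of \cite{openai} is used.

Section \ref{gen} sets up notation and some linear algebra. Section
\ref{meansec} derives Theorem \ref{meanthm} from Theorem \ref{seathm}.
Section \ref{growthsec} reduces the entropy formula to two estimates, which
are proved in Sections \ref{away} and \ref{close}. Section \ref{ergsec}
treats the Bernoulli property. Two geometric lemmas, and the dependence on
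$g,$ are left to Section \ref{subsec}.

We do not try to optimize $\gamma,$ and our error term does not determine the
sign of $\Lambda-R,$ which is positive for strong twists in the experiments
of \cite{lssw}. Nor do we settle Question \ref{q1} for arbitrary $F.$

\section{Generalities on twists and matrices}\label{gen}

Let $\Phi$ be filling and $T=f_k\circ\Phi.$ Put
\[
z=u\circ\Phi,\quad\phi=\psi\circ\Phi,\quad Y=\partial_\psi,\quad
X=\Phi^*Y,\quad y=dz(Y).
\]
Both $(u,\psi)$ and $(z,\phi)$ are area-preserving coordinates, and $T$ sends
the point with coordinates $(z,\phi)$ to the point with
$(u,\psi)=(z,\phi+k\omega(z)).$ We have $|Y|=\sqrt{1-u^2}.$ Since $Y$ and $X$
are the Hamiltonian vector fields of $u$ and $z,$
\begin{equation}\label{ybound}
|y|=|du(X)|=|X\times Y|\leq C\min(|Y|,|Y\circ T|).
\end{equation}

Extend $\Phi$ to a smooth self-map of the closed unit ball. This extends $z$
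and $T,$ and
\begin{equation}\label{DT}
\begin{split}
DT_xv&=\rot_{k\omega(z)}\bigl(D\Phi_xv+k\omega'(z)\,dz(v)\,Y(\Phi x)\bigr)\\
&=k\omega'(z)\,dz(v)\,Y(Tx)+O(|v|).
\end{split}
\end{equation}
Let $M$ be a fixed multiple of $k,$ large enough that $\|DT\|\leq M$ on the
ball. Then $\|D^dT\|\leq CM^d$ for $d\leq4,$ and
\begin{equation}\label{lip}
\|DT_x-DT_{x'}\|\leq CM\bigl(|x-x'|+M|z(x)-z(x')|\bigr).
\end{equation}

\subsection*{Reversing time}
Let $\iota$ be the reflection $\psi\mapsto-\psi,$ and put
$\Psi=\iota\circ\Phi$ and $\tilde\Phi=\iota\circ\Phi^{-1}\circ\iota.$ Then
$\tilde\Phi\in\mathcal D$ is filling, and
\[
\Psi\circ T^{-1}\circ\Psi^{-1}=f_k\circ\tilde\Phi=:\tilde T.
\]
A tilde will mark objects belonging to $\tilde T.$ We have $u\circ\Psi=z,$
$\tilde z\circ\Psi=u,$ $\tilde\phi\circ\Psi=-\psi$ and
$|\tilde y\circ\Psi|=|y|.$ It will matter that $\Psi$ \emph{reverses}
orientation.

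\subsection*{Constants}
In Section \ref{subsec} we attach to $(\omega,\Phi)$ an integer $\nu\geq3$
and a number $\delta_*\in(0,1)$ for which the next lemma and Lemma
\ref{chain} hold.

\begin{lemma}\label{thin}
Let $0<\delta<\delta_*.$ Then $\max(|Y|,|Y\circ\Phi|)\geq\delta$ everywhere.
On each latitude other than the poles, the longitudes at which
$|y|\leq\delta^\nu|Y|$ can be covered by $\nu$ intervals of length $\delta.$
The same holds for $\tilde y.$
\end{lemma}

In particular,
\begin{equation}\label{sublevel}
m\{|y|<\delta^{\nu+1}\}\leq C\delta\qquad(0<\delta<\delta_*).
\end{equation}
Constants $C,$ and the bounds implicit in $O(\cdot)$ and $o(1),$ depend only
on $\omega,$ on $\nu,$ and on bounds for finitely many derivatives of
$\Phi^{\pm1}.$ We always assume that $k$ is large. Lemmas \ref{thin} and
\ref{chain} are used only for $\delta$ at most a fixed negative power of $M,$
so ``large'' means
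\begin{equation}\label{large}
k\geq C\delta_*^{-C}.
\end{equation}
Set $\eta=1/100.$ A constant $c\in(0,10^{-4}),$ depending only on $\nu,$ will
be chosen in Section \ref{close}. Put
\[
c_0=c/24,\qquad B=\{|y|<M^{-c_0}\},\qquad\mu=M^{-c_0/(\nu+1)},
\]
so that $m(B)\leq C\mu.$

\subsection*{Growth}
For $x\in\sph$ write $x_i=T^ix,$ and for $a\leq b$ let $A_{a,b}$ be the
derivative of $T^{b-a}$ on the tangent plane at $x_a.$ The \emph{shortfall}
on $[a,b]$ is
\[
\Delta(a,b)=\Delta_x(a,b)=(b-a)-\log_M\|A_{a,b}\|\geq0.
\]
Extending the interval by one step increases $\Delta$ by an amount in
$[0,2].$ Also $\tilde\Delta_{\Psi x}(0,j)=\Delta_x(-j,0)+o(1),$ uniformly in
$j.$

\begin{lemma}\label{linear}
Let $\theta\leq\eta,$ and suppose that $\Delta(0,i)\leq\theta i$ for
$0\leq i\leq j.$ Let $G_i=\|A_{0,i}\|,$ and let $s_i$ be a unit vector most
contracted by $A_{0,i}.$ Then for $1\leq i\leq l\leq j$
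\[
|A_{0,i}s_l|\leq CM^{-i+3\theta i},\qquad
\|A_{i,l}\|\leq CM^{-i+3\theta i}G_l,
\]
and the angle between the lines of $s_l$ and $X(x)$ is $O(M^{-1+\theta}).$
The same holds for $T^{-1},$ with $Y$ in place of $X.$
\end{lemma}
\begin{proof}
We have $G_{i+1}\sin\angle(s_i,s_{i+1})\leq|A_{0,i+1}s_i|\leq M/G_i.$
Summing gives $\angle(s_i,s_l)\leq CM^{-2i+3\theta i},$ and hence the first
bound. The inverse of $A_{0,l}$ takes an orthonormal basis to $G_ls_l$ and
$G_l^{-1}s_l^\perp.$ Therefore
\[
\|A_{i,l}\|=\|A_{0,i}A_{0,l}^{-1}\|\leq G_l|A_{0,i}s_l|+G_i/G_l,
\]
which gives the second. Finally $|DT\,X|\leq C|X|$ by \eqref{DT}, so
$\angle(s_1,X)\leq C/G_1.$ For $T^{-1}$ use $|DT^{-1}Y|\leq C|Y|.$
\end{proof}

\begin{lemma}\label{step}
Let $J=k\omega'(z)\,|y|\,|Y\circ T|/|Y|.$ Suppose that $a\leq i,$ that
$x_i\notin B,$ and that $\Delta(l,i)\leq\eta(i-l)$ for $a\leq l\leq i.$ Then
$\Delta(a,i+1)\leq\Delta(a,i)+3c_0.$ If $a<i,$ then moreover
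\[
\log\|A_{a,i+1}\|-\log\|A_{a,i}\|=\log J(x_i)+O(M^{-1/2}).
\]
\end{lemma}
\begin{proof}
At $x_i$ we have $J\geq M^{1-2c_0}/C$ by \eqref{ybound}, and
$|DT\,Y|/|Y|=J+O(1)$ by \eqref{DT}. This settles the case $a=i.$ If $a<i,$
then $G=\|A_{a,i}\|\geq M^{1-\eta},$ and $A_{a,i}$ takes an orthonormal basis
to $Gv$ and $G^{-1}v^\perp.$ Lemma \ref{linear} for $T^{-1}$ gives
$v=\pm Y/|Y|+O(M^{-1+\eta}).$ Hence
$\|A_{a,i+1}\|/G=|DT\,v|+O(M/G^2)=J+O(M^\eta).$
\end{proof}

\section{Proof of Theorem \ref{meanthm}}\label{meansec}

We assume Theorem \ref{seathm}. Let $\zeta=u\circ Q$ and $V=P_*Y.$ The sets
where $|d\zeta|$ or $|V|$ is less than $s$ have measure $O(s^2).$ As in
\eqref{DT},
\[
\|DF_k\|=k\omega'(\zeta)\,|d\zeta|\,|V\circ F_k|+O(1).
\]
For $A\in SL(2,\reals),$ the mean of $\log|Av|$ over the unit circle is
$\log\frac12(\|A\|+\|A\|^{-1})$ (see \cite{ab}). Treating separately the set
where $|d\zeta|$ or $|V\circ F_k|$ is less than $k^{-1/4},$ we get
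\begin{equation}\label{Rform}
R(F_k)=\log\frac k2+\int\log\bigl(\omega'(u)\,|d\zeta|\,|V|\bigr)\,dm
+O(k^{-1/3}).
\end{equation}

The map $g\circ F_k$ is conjugate to $f_k\circ(Q\circ g\circ P),$ for which
the function $y$ is $y_g(x)=d\zeta\bigl(g\,V(Px)\bigr).$ A Haar-random
rotation takes a fixed unit tangent vector to a uniformly distributed one,
and the mean of $\log|\cos|$ is $-\log2.$ So $\log|y_g(x)|$ is square
integrable in $(g,x),$ and
\[
\iint\log|y_g|\,dm\,dg=\int\log\bigl(|d\zeta|\,|V|\bigr)\,dm-\log2.
\]
Now integrate Theorem \ref{seathm}(1) over $g.$ The exceptional $g$
contribute $O(k^{-\gamma/2}),$ by the Cauchy--Schwarz inequality and the
bound $0\leq h_m\leq\log M.$ The result agrees with \eqref{Rform}, and the
theorem follows after decreasing $\gamma.$ \qed

\section{A lower bound on the growth of the derivative}\label{growthsec}

For $0\leq N\leq\infty$ put
\begin{align*}
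E^+_N(\theta)&=\{x:\Delta(0,j)>\theta j\text{ for some }1\leq j\leq N\},\\
E^-_N(\theta)&=\{x:\Delta(-j,0)>\theta j\text{ for some }1\leq j\leq N\},
\end{align*}
and $e_N=m(E_N^+(c/4))+m(E_N^-(c/4)).$ The main estimate says that most
orbits never fall far behind the maximal rate of growth.

\begin{theorem}\label{growth}
$e_\infty\leq C\mu.$
\end{theorem}

A long orbit segment can have a large shortfall for two reasons. Either many
of its points see a shortfall both in their past and in their future, or it
consists of two fast pieces which cancel each other. The next two theorems
deal with these cases.

\begin{theorem}\label{product}
Let $Z_N=T^{-1}E_N^+(2c)\cap TE_N^-(2c).$ Uniformly in $N<\infty,$
\[
m(Z_N)\leq o(1)\,e_N+\mu^{-1/2}e_N^2+C\mu.
\]
\end{theorem}

\begin{theorem}\label{fold}
If $c$ is small enough in terms of $\nu,$ there are $\kappa>0$ and $n_0,$
depending only on $\nu$ and $c,$ with the following property. For
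$p,q\geq0$ with $n=p+q\geq n_0,$ the set
\[
\mathcal F_{p,q}=\{x:\Delta(-p,0)\leq5cn,\ \Delta(0,q)\leq5cn,\
\Delta(-p,q)>\eta n\}
\]
has measure at most $M^{-\kappa n}.$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{growth}]
We may assume $n_0\geq\max(6/c,2/\kappa).$ Let $d_N=m(E_N^-(\eta))+\mu.$ By
Lemma \ref{step}, if $b-a\leq N+1$ then
\[
\Delta(a,b)\leq3c_0(b-a)+2\,\#\{a\leq i<b:x_i\in B\cup E_N^-(\eta)\}.
\]
Since $3c_0=c/8,$ the maximal ergodic theorem for $T$ and $T^{-1}$ gives
\begin{equation}\label{rec1}
e_{N+1}\leq Cd_N.
\end{equation}
Next we show that
\begin{equation}\label{rec2}
d_N\leq C\bigl(m(Z_N)+\mu\bigr).
\end{equation}
Let $x\in E_N^-(\eta),$ so that $\Delta(-n,0)>\eta n$ for some $n\leq N.$
There are three cases.

First, suppose $n<n_0.$ By Lemma \ref{step} and induction on $b-a,$ we have
$\Delta(a,b)\leq3c_0(b-a)$ whenever $x_a,\dots,x_{b-1}$ avoid $B.$ So one of
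$x_{-n_0},\dots,x_{-1}$ lies in $B.$ Such $x$ have measure at most $C\mu.$

Second, suppose that at least $cn$ of the points $x_{-n},\dots,x_{-1}$ lie in
$Z_N.$ By the maximal ergodic theorem such $x$ have measure at most
$m(Z_N)/c.$

In the remaining case, let $a$ be the largest integer in $[-n,0]$ with
$\Delta(-n,a)\leq2c(a+n),$ and let $b$ be the smallest integer in $[a,0]$
with $\Delta(b,0)\leq2c|b|.$ Then $x_i\in Z_N$ whenever $a+1<i<b-1.$ So
$b-a\leq cn+3,$ and $\Delta(a,0)\leq2cn+2(cn+3)\leq5cn.$ Thus
$x_a\in\mathcal F_{a+n,-a}.$ By Theorem \ref{fold} such $x$ have measure at
most $\sum_{n\geq n_0}(n+1)M^{-\kappa n}\leq\mu.$ This proves \eqref{rec2}.

Combining \eqref{rec1}, \eqref{rec2} and Theorem \ref{product}, we find
$C_1\geq1$ with
\[
d_{N+1}\leq o(1)\,d_N+C_1\mu^{-1/2}d_N^2+C_1\mu,\qquad d_0=\mu.
\]
Since $\mu=o(1),$ induction gives $d_N\leq2C_1\mu$ for all $N.$ Now use
\eqref{rec1}.
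\end{proof}

\begin{proof}[Proof of Theorem \ref{seathm}(1)]
The set $B'=B\cup E^-_\infty(\eta)$ has measure at most $C\mu.$ For $i\geq1,$
the increment $\log\|A_{0,i+1}\|-\log\|A_{0,i}\|$ equals
$\log J(x_i)+O(M^{-1/2})$ if $x_i\notin B',$ and it is always at most
$\log M$ in absolute value. By \eqref{ybound} and \eqref{sublevel},
$\int_{B'}|\log J|\,dm\leq C\mu\log M.$ Pesin's formula now gives
\[
h_m(T)=\lim_{n\to\infty}\frac1n\int\log\|A_{0,n}\|\,dm
=\int\log J\,dm+O(\mu\log M).
\]
The integrals of $\log|Y\circ T|$ and $\log|Y|$ cancel, and $z$ has the same
distribution as $u.$ This is the stated formula.
\end{proof}

\section{Away from tangencies}\label{away}

We prove Theorem \ref{product} by covering the two sets that define $Z_N$
with thin strips, which follow the level curves of $z$ and of $u$
respectively. Let $\rho_i=M^{-3(i+1)/4}.$ For $r=1,2,$ let $V_r=V_r(x,j)$ be
the set of $x'\in\sph$ with
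\[
k\,|\omega(u(x'))-\omega(u(x))|\leq10r,\qquad
|x_i'-x_i|\leq r\rho_i\quad(0\leq i\leq j).
\]
We write $u',\psi',\dots$ for the coordinates of $x',$ and measure
differences of angles on the circle.

\begin{lemma}\label{box}
Suppose that $j\geq1,$ that $|y(x)|\geq M^{-c},$ and that
$\Delta_x(0,i)\leq2ci$ for $i\leq j.$
\begin{enumerate}
\item For $x'\in V_2$ and $l\leq j$ we have
$\Delta_{x'}(0,l)=\Delta_x(0,l)+o(1).$
\item $V_1$ contains an $M^{1/2}$-Lipschitz graph $\psi=\psi(u)$ through $x,$
defined on the whole interval $k|\omega(u)-\omega(u(x))|\leq10.$
\item There is $w>0$ such that $m(V_1)\geq w/(Ck)$ and
\[
|\psi'-\psi''|\leq8w+M^{1/2}|u'-u''|\qquad(x',x''\in V_2).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Pi_v$ be the orthogonal projection of $\reals^3$ onto $v^\perp,$ and
let $\bar A_i=DT_{x_i}\Pi_{x_i}.$ Given $x',x''\in V_2$ and $i<j,$ let
\[
A_i'=\Bigl(\int_0^1DT_{sx_i'+(1-s)x_i''}\,ds\Bigr)\Pi_{x_i'+x_i''}.
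\]
The product $A'_{0,l}=A'_{l-1}\cdots A'_0$ sends $x'-x''$ to $x_l'-x_l''.$
When $x'=x''$ it equals $DT^l_{x'}\Pi_{x'}.$ Since $z=u\circ T,$ on the chord
$[x_i',x_i'']$ we have
$|z-z(x_i)|\leq C(\rho_{i+1}+\rho_i^2)\leq C\rho_{i+1}.$ So \eqref{lip} gives
$\|A_i'-\bar A_i\|\leq CM^{1-(i+1)/2},$ and in particular
$\|A'_{0,i}\|\leq2M^i.$ Now
\[
A'_{0,l}-\bar A_{0,l}=\sum_{i<l}\bar A_{i+1,l}(A_i'-\bar A_i)A'_{0,i},
\]
and Lemma \ref{linear} yields
\begin{equation}\label{perturb}
\|A'_{0,l}-\bar A_{0,l}\|\leq CG_l\sum_{i\geq0}M^{-(i+1)(1/2-6c)}
\leq M^{-1/3}G_l\quad(1\leq l\leq j).
\end{equation}
This proves (1).

At every point of $V_2$ we therefore have $|y|\geq M^{-c}/2$ and
$|Y|\geq M^{-c}/C,$ and Lemma \ref{linear} applies with $\theta=3c.$ By
\eqref{ybound}, the smooth line field $s_j$ satisfies
$|du(s_j)|\geq M^{-c}/C$ on $V_2.$ Follow its integral curve from $x$ in
either direction. As long as the curve stays in $V_1$ it has length at most
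$CM^{c-1},$ and its $i$th image has length at most
$CM^{c-1}M^{-i+9ci}<\rho_i/2.$ So it can leave $V_1$ only at an end of the
interval in (2). Its slope $|d\psi/du|$ is at most $CM^{2c}.$ This proves
(2).

Let $L_l=|A_{0,l}Y(x)|.$ By Lemma \ref{linear} and \eqref{ybound},
$L_l\geq G_l|Y\times s_l|\geq M^{-c}G_l/C.$ Put
$w=\min_{1\leq l\leq j}\rho_l/L_l;$ note that $w\leq\rho_0.$ If a point of
$V_1$ moves with velocity $Y,$ then by \eqref{perturb} its $l$th image moves
with speed at most $2L_l.$ So all rotations of the graph by angles at most
$w/4$ lie in $V_1,$ and $m(V_1)\geq w/(Ck).$ Finally, for $x',x''\in V_2,$
\[
x'-x''=(\psi'-\psi'')\bigl(Y(x)+O(M^{-1/2})\bigr)+O(M^c|u'-u''|).
\]
Hence, by \eqref{perturb},
\[
4\rho_l\geq|x_l'-x_l''|\geq\tfrac12L_l|\psi'-\psi''|-CM^cG_l|u'-u''|.
\]
Taking the $l$ which realizes $w$ completes the proof of (3).
\end{proof}

A \emph{$z$-strip of width $w\leq C/k$} is a closed set, any two points of
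which satisfy $|z'-z''|\leq w+Ck^{-1}|\phi'-\phi''|.$ A \emph{$u$-strip} is
defined in the same way using $(u,\psi).$ In the situation of Lemma
\ref{box}, cut $V_2$ into twenty pieces on each of which $k\omega(u)$ varies
by at most $2.$ Since $\psi\circ T=\phi+k\omega(z)$ and $2<\pi,$ two points
in the preimage of one piece satisfy
\[
k|\omega(z')-\omega(z'')|\leq|\phi'-\phi''|+8w+M^{1/2}|z'-z''|.
\]
So $T^{-1}V_2$ is a union of twenty $z$-strips of width at most $Cm(V_1).$

\begin{proof}[Proof of Theorem \ref{product}]
From $E_N^+(c)$ discard the points $x$ such that $x_i\in B$ for some
$0\leq i\leq2/c.$ They have measure at most $C\mu.$ For a remaining $x,$ let
$j=j(x)$ be the first time with $\Delta(0,j)>cj.$ Lemma \ref{step} shows that
$j\geq2/c.$ So $\Delta(0,j)\leq cj+2\leq2cj,$ and Lemma \ref{box} applies. By
its first part, $V_1(x,j)\subset E_N^+(c/2).$

Choose a maximal disjoint family of the sets $V_1(x,j(x)),$ proceeding in
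order of increasing $j.$ Each $V_1(x,j(x))$ then meets a chosen
$V_1(x^*,j^*)$ with $j^*\leq j(x),$ and so $x\in V_2(x^*,j^*).$ Therefore,
apart from a set of measure $C\mu,$ the set $T^{-1}E_N^+(c)$ is covered by
$z$-strips of total width at most $Ce_N.$ Apply the same argument to
$\tilde T,$ and note that $\Psi E_N^-(2c)\subset\tilde E_N^+(c)$ and
$\tilde E_N^+(c/2)\subset\Psi E_N^-(c/4).$ Apart from a set of measure
$C\mu,$ the set $TE_N^-(2c)$ is thus covered by $u$-strips of total width at
most $Ce_N.$ It remains to intersect the two covers. Define $y_0$ and
$\delta$ by
\begin{equation}\label{y0}
y_0=\mu^{1/10}=\tfrac12\delta^{\nu+1}.
\end{equation}

Where $|y|<y_0$ and $|Y|\geq\delta,$ we have $|y|/|Y|\leq\delta^\nu/2.$ On a
$u$-strip the height varies by at most $C/k,$ and at a fixed longitude this
changes $y/|Y|$ by $O(k^{-1/2}).$ By Lemma \ref{thin}, the points in question
occupy a set of longitudes of measure at most $\nu\delta$ in each $u$-strip.
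Their total measure is at most $C\delta e_N.$ At the other points with
$|y|<y_0$ we have $|Y\circ\Phi|\geq\delta,$ and the same argument applies to
$\tilde y$ and the $z$-strips.

The set $\{|y|\geq y_0\}$ can be covered by $Cy_0^{-2}$ discs of radius
$y_0/C,$ in each of which
\[
|x'-x''|\leq Cy_0^{-1}(|u'-u''|+|z'-z''|)
\]
and $\phi,\psi$ are $Cy_0^{-1}$-Lipschitz. Since $y_0^{-2}=o(k),$ a $z$-strip
of width $w$ and a $u$-strip of width $w'$ meet such a disc in a set of
diameter at most $Cy_0^{-1}\max(w,w').$ Computed in the coordinates of the
thinner strip, its area is at most $Cy_0^{-2}ww'.$ Summing over discs and
strips gives $Cy_0^{-4}e_N^2\leq\mu^{-1/2}e_N^2.$
\end{proof}

\section{Close to a tangency}\label{close}

We now prove Theorem \ref{fold}. On $\mathcal F_{p,q}$ the directions
contracted in the future and in the past are exponentially close. Along a
curve, each of these directions oscillates at many scales. We show that, at
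a positive proportion of the scales, the two oscillations can agree only on
a small part of the curve.

\subsection{The model}
On $\{y\neq0\}$ let $\Gamma=\partial_uz/\partial_\psi z,$ and define
$\tilde\Gamma$ likewise from $\tilde z.$ Primes on $\Gamma$ and
$\tilde\Gamma$ denote $\partial_\psi.$ A \emph{state} is a point
$\xi=(x,\tilde x,\alpha,\tilde\alpha)$ of
$\sph\times\sph\times\mathbb S^1.$ States move by the flow
\[
\xi^\tau=(\rot_{\alpha\tau}x,\ \rot_{\tilde\alpha\tau}\tilde x,\
\alpha,\ \tilde\alpha).
\]
Put $\underline y(\xi)=\min(|y(x)|,|\tilde y(\tilde x)|)$ and
$\inn\xi=(u(x),u(\tilde x),\alpha,\tilde\alpha).$ If $\underline y(\xi)>0,$
put also
\[
\cC(\xi)=\alpha\Gamma'''(x)+\tilde\alpha\tilde\Gamma'''(\tilde x),\qquad
\out\xi=\bigl(z(x),\tilde z(\tilde x),\alpha_+,\tilde\alpha_+\bigr),
\]
where $(\alpha_+,\tilde\alpha_+)$ is the unit vector in the direction of
$(\omega'(z)y\alpha,\ \omega'(\tilde z)\tilde y\tilde\alpha).$ The following
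lemma is proved in Section \ref{subsec}. The distance to the empty set is
$+\infty.$

\begin{lemma}\label{chain}
There are compact sets
\[
[-1,1]^2\times\mathbb S^1=\cK_0\supset\cK_1\supset\cK_2\supset\cK_3=\emptyset
\]
with the following property. If $r\in\{0,1,2\},$ $0<\delta<\delta_*$ and
$\dist(\inn\xi,\cK_{r+1})\geq\delta,$ then the $\tau\in[-1,1]$ for which
\[
\underline y(\xi^\tau)\geq\delta,\qquad|\cC(\xi^\tau)|\leq\delta^\nu,\qquad
\dist(\out\xi^\tau,\cK_r)\leq\delta^\nu
\]
can be covered by $\nu$ intervals of length $\delta.$
\end{lemma}

Set $\delta_0=M^{-1/100}$ and $\delta_{r+1}=\delta_r^{1/(2\nu)}.$ Below,
exponents $O(\epsilon)$ have absolute implied constants. We fix $\epsilon>0,$
depending only on $\nu,$ so small that each factor $M^{O(\epsilon)}$ which
occurs is at most $\delta_3^{-1/2}.$ We then fix
$c=10^{-4}\eta\epsilon,$ and take $n_0$ large.

\subsection{Slopes along a curve}
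Let $x\in\mathcal F_{p,q}.$ Since $\Delta(-p,q)\leq\Delta(-p,0)+2q,$ we have
$q\geq\eta n/3,$ and likewise $p\geq\eta n/3.$ The sine of the angle between
the directions most contracted by $DT^q_x$ and by $DT^{-p}_x$ is at most
\begin{equation}\label{angle}
\frac{\|A_{-p,q}\|}{\|A_{-p,0}\|\,\|A_{0,q}\|}\leq M^{-(\eta-10c)n}.
\end{equation}
Cover $\sph$ by finitely many fixed compact rectangles, lying in smooth
charts $x(t,s)$ with $\det(x,\partial_tx,\partial_sx)=1.$ With each chart
include the one obtained by $(t,s)\mapsto(s,-t).$ Write
\begin{gather*}
x_i=T^ix(t,s),\qquad v_i=\partial_tx_i,\qquad w_i=\partial_sx_i,\\
\tilde x_i=\tilde T^i\Psi x(t,s),\qquad\tilde v_i=\partial_t\tilde x_i,\qquad
\tilde w_i=-\partial_s\tilde x_i.
\end{gather*}
The minus sign makes both frames positively oriented. By \eqref{angle}, at
every point of $\mathcal F_{p,q}$ one of our charts satisfies
\begin{equation}\label{expand}
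|v_q|\geq\|A_{0,q}\|/C,\qquad|\tilde v_p|\geq\|A_{-p,0}\|/C.
\end{equation}
Fix a chart and a value of $s.$ By Fubini's theorem it is enough to bound the
length of the set $\mathcal E$ of those $t$ for which
$x(t,s)\in\mathcal F_{p,q}$ and \eqref{expand} holds.

Define slopes $\sigma_i$ by $w_i=\sigma_iv_i+(x_i\times v_i)/|v_i|^2,$ and
$\tilde\sigma_i$ in the same way. Applying $A=DT_{x_i}$ gives
\begin{equation}\label{incr}
\sigma_{i+1}-\sigma_i=
\frac{\langle Av_i,A(x_i\times v_i)\rangle}{|v_i|^2\,|Av_i|^2},\qquad
|\sigma_{i+1}-\sigma_i|\leq\frac M{|v_i||v_{i+1}|}.
\end{equation}
The vector $DT^{-p}(w_0+\tilde\sigma_pv_0)$ has length at most
$C/|\tilde v_p|,$ and its image under $A_{-p,q}$ has length at least
$|\sigma_q+\tilde\sigma_p||v_q|.$ So \eqref{angle} and \eqref{expand} give
\begin{equation}\label{tangent}
|\sigma_q+\tilde\sigma_p|\leq M^{-\eta n/2}\qquad\text{on }\mathcal E.
\end{equation}

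Let $\ell_i=1-\log_M(|v_{i+1}|/|v_i|)\geq0.$ Call $j\in[1,q)$ \emph{regular}
at $t$ if the average of $\ell_i$ is at most $\epsilon$ on every interval of
integers in $[0,q)$ which contains $j.$ On $\mathcal E$ we have
$\sum_{i<q}\ell_i\leq6cn.$ A finite union of intervals has a subcover of
multiplicity at most two, so at most $12cn/\epsilon$ indices in $[1,q)$ are
not regular. Put
\[
a_j=k\omega'(z(x_{j-1}))\,dz(v_{j-1}).
\]
Then $v_j=a_jY(x_j)+O(|v_{j-1}|)$ by \eqref{DT}. All of this, and the next
lemma, applies equally to the objects with a tilde, with $p$ in place of $q.$

\begin{lemma}\label{local}
There is an absolute constant $K$ with the following property. Let $j$ be
regular at $t.$ Then, at $t,$
\begin{gather}
|y(x_j)|\geq M^{-K\epsilon},\qquad
\tfrac12|v_j|\leq|a_j|\leq M^{K\epsilon}|v_j|,\label{loc1}\\
a_{j+1}=k\omega'(z(x_j))\,y(x_j)\,a_j\,(1+O(M^{-1/2})),\label{loc2}\\
|\sigma_q-\sigma_{j+1}|\leq M^{-2+K\epsilon}a_j^{-2}.\label{loc3}
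\end{gather}
Let $a=a_j(t),$ let $\hat x(t')=\rot_{a(t'-t)}x_j(t),$ and let $H\geq|a|.$
There is a polynomial $\mathsf p$ of degree at most $2$ such that, for
$|t'-t|\leq M^{-K\epsilon}/H,$
\begin{gather}
a_j(t')=a\,(1+O(M^{-1/2})),\qquad x_j(t')=\hat x(t')+O(M^{-1/2}),
\label{loc4}\\
\sigma_{j+1}(t')=\mathsf p(t')+a^{-2}\Gamma(\hat x(t'))+O(M^{-1/4}H^{-2}).
\label{loc5}
\end{gather}
\end{lemma}
\begin{proof}
For $i\leq j$ put $W_i=|v_j(t)|M^{-(1-2\epsilon)(j-i)}.$ By regularity, at
$t$ we have
\begin{align*}
M^{-2\epsilon(j-i)}W_i\leq|v_i|&\leq W_i&&(0\leq i\leq j),\\
|v_i|&\geq M^{(1-\epsilon)(i-j)}|v_j|&&(j\leq i\leq q).
\end{align*}
So $v_j=aY+O(M^{-1+2\epsilon}|v_j|)$ and $|a|\leq CM^{2\epsilon}|v_j|.$ The
lower bound for $|v_{j+1}|$ and \eqref{DT} force
$|dz(v_j)|\geq M^{-\epsilon}|v_j|/C.$ These facts give \eqref{loc1} and
\eqref{loc2}. Summing \eqref{incr} over $i>j$ gives \eqref{loc3}.

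We claim that, for $i\leq j$ and $|t'-t|\leq M^{-5\epsilon}/W_i,$
\begin{equation}\label{derivs}
|\partial_t^dx_i(t')|\leq K_dW_i^d\qquad(1\leq d\leq4),
\end{equation}
where $(K_1,\dots,K_4)=(2,M^{5\epsilon},M^{12\epsilon},M^{21\epsilon}).$ For
each $i,$ the case $d=1$ follows from the case $d=2$ and
$|v_i(t)|\leq W_i.$ For $d\geq2$ use induction on $i,$ starting from
$W_0\geq1/C.$ In the chain rule for $\partial_t^dx_{i+1},$ the term
$DT\,\partial_t^dx_i$ is at most $MK_dW_i^d\leq\frac12K_dW_{i+1}^d.$ Every
other term is at most
\[
CM^dW_i^d\prod_\lambda K_{d_\lambda}
=CM^{2d\epsilon}W_{i+1}^d\prod_\lambda K_{d_\lambda},
\qquad\sum_\lambda d_\lambda=d,\quad d_\lambda<d,
\]
and hence at most $CM^{-\epsilon}K_dW_{i+1}^d.$ This proves \eqref{derivs}.

From now on let $|t'-t|\leq M^{-K\epsilon}/|a|,$ with $K$ large. In the
formula \eqref{incr} we may replace $A$ by
$\hat A=M^{-1}\rot_{-k\omega(z)}DT.$ By \eqref{DT}, this matrix function and
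its derivatives in $x$ are bounded. Put $\hat v=v_i/W_i,$ where $i\leq j.$ At
$t,$ both $|\hat v|$ and $|\hat A\hat v|$ are at least
$M^{-2\epsilon(j-i+1)}.$ They stay above half of this bound, because by
\eqref{derivs} the pair $(x_i,\hat v)$ moves by at most
$CM^{(5-K)\epsilon}W_i/W_j.$ Differentiating \eqref{incr} three times and
using \eqref{derivs}, we get
\[
|\partial_t^3(\sigma_{i+1}-\sigma_i)|\leq M^{O(\epsilon)(j-i+1)}W_i.
\]
Since $|\partial_t^3\sigma_0|\leq CW_0,$ summation gives
\begin{equation}\label{third}
|\partial_t^3\sigma_j|\leq M^{-1+O(\epsilon)}|a|,\qquad
|\partial_t^3\sigma_{j+1}|\leq M^{O(\epsilon)}|a|.
\end{equation}

By \eqref{derivs} for $i=j-1,$ we have
$|\partial_ta_j|\leq M^{-1+O(\epsilon)}a^2$ and
\[
v_j(t')=a\bigl(Y(x_j(t'))+O(M^{-1+O(\epsilon)})\bigr).
\]
Integrating, we obtain \eqref{loc4}, in fact with errors
$M^{-1+O(\epsilon)}.$ As $K$ is large, $|y(\hat x(t'))|\geq|y(x_j(t))|/2.$
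Insert \eqref{DT} into \eqref{incr}, and use \eqref{ybound} and
$x\times Y=|Y|^2\partial_u.$ At $t'$ this gives
\begin{align*}
\sigma_{j+1}-\sigma_j
&=\frac1{|v_j|^2}\Bigl(\frac{dz(x_j\times v_j)}{dz(v_j)}
+O(M^{-1+O(\epsilon)})\Bigr)\\
&=a^{-2}\bigl(\Gamma(\hat x(t'))+O(M^{-1+O(\epsilon)})\bigr).
\end{align*}
If $|a|\geq M^{-1/3}H,$ this proves \eqref{loc5}, with $\mathsf p$ the Taylor
polynomial of $\sigma_j.$ If $|a|<M^{-1/3}H,$ take instead the Taylor
polynomial of $\sigma_{j+1}-a^{-2}\Gamma\circ\hat x.$ By \eqref{third} the
third derivative of this function is at most $M^{O(\epsilon)}|a|,$ so the
error is at most $M^{O(\epsilon)}|a|H^{-3}\leq M^{-1/4}H^{-2}.$
\end{proof}

\subsection{Proof of Theorem \ref{fold}}
A \emph{level} is a multiple $l$ of $10$ with $10\leq l\leq\eta n/10.$ Given
$t\in\mathcal E$ and a level $l,$ let $j$ be the first index with
$|v_j|\geq M^l,$ and let $j'$ be the first index with
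$|\tilde v_{j'}|\geq M^{-1/2}|v_j|.$ Then
\[
M^l\leq|v_j|<M^{l+1},\qquad M^{-1/2}\leq|\tilde v_{j'}|/|v_j|<M^{1/2}.
\]
These indices exist, with $3\leq j<q$ and $3\leq j'<p,$ because $|v_q|$ and
$|\tilde v_p|$ exceed $M^{\eta n/4}.$ Call $l$ \emph{usable} if $j-r$ and
$j'-r$ are regular, on their respective sides, for $r=0,1,2.$ Both $j$ and
$j'$ increase by at least $8$ from one level to the next, so an irregular
index spoils at most one level. Hence the number of usable levels is at least
\[
\eta n/100-1-24cn/\epsilon\geq\eta n/200.
\]

For a usable level and $r=0,1,2,$ put
\[
H_r=(a_{j-r}^2+\tilde a_{j'-r}^2)^{1/2},\qquad
\xi_r=\Bigl(x_{j-r},\ \tilde x_{j'-r},\ \frac{a_{j-r}}{H_r},\
\frac{\tilde a_{j'-r}}{H_r}\Bigr).
\]
By \eqref{loc1}, $M^{l-3}\leq H_r\leq M^{l+2},$ and both $|a_{j-r}|$ and
$|\tilde a_{j'-r}|$ are at least $M^{-1/2-O(\epsilon)}H_r.$ By \eqref{loc2},
\[
\inn\xi_{r-1}=\out\xi_r+O(M^{-1/2})\qquad(r=1,2).
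\]
It follows that, for some $r\in\{0,1,2\},$ one of these alternatives holds:
\begin{itemize}
\item[(A$_r$)] $|\cC(\xi_r)|>\delta_0;$
\item[(B$_r$)] $|\cC(\xi_r)|\leq\delta_0,$
$\dist(\out\xi_r,\cK_r)\leq2\delta_r,$ and
$\dist(\inn\xi_r,\cK_{r+1})\geq\delta_{r+1}.$
\end{itemize}
Indeed, take the least $r$ for which the last inequality holds. There is one,
because $\cK_3$ is empty.

The \emph{type} of $t$ is the list of its usable levels, each with its
indices $j,j'$ and the first of the six alternatives that holds. The indices
increase with the level, so there are at most $C^n$ types. Let
$\mathcal E'\subset\mathcal E$ consist of the points of one type, and let $l$
be a usable level of that type.

\smallskip
\noindent\emph{Claim. For each $t\in\mathcal E'$ there is
$\rho\in[M^{-l-3},M^{-l+3}]$ such that $\mathcal E'\cap[t-\rho,t+\rho]$ can be
covered by $\nu$ intervals of length $\delta_3^{1/2}\rho.$}
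\smallskip

Let $r$ be the index of the alternative recorded at level $l.$ Write
$\xi=\xi_r(t)=(x,\tilde x,\alpha,\tilde\alpha),$ $H=H_r(t)$ and
$t'=t+\tau/H.$

In case (A$_r$) take $\rho=\delta_0^2/H.$ Suppose $t'\in\mathcal E'$ and
$|\tau|\leq\delta_0^2.$ On both sides use \eqref{loc3} at $t',$ and
\eqref{loc4} and \eqref{loc5} at $t.$ Since
$M^{-\eta n/2}\leq M^{-1}H^{-2},$ multiplying \eqref{tangent} by $H^2$ gives
$|\Theta(\tau)|\leq CM^{-1/4},$ where
\[
\Theta(\tau)=\mathsf q(\tau)+\alpha^{-2}\Gamma(\rot_{\alpha\tau}x)
+\tilde\alpha^{-2}\tilde\Gamma(\rot_{\tilde\alpha\tau}\tilde x)
\]
and $\mathsf q$ is a polynomial of degree at most $2,$ independent of $t'.$
Now $\Theta'''(\tau)=\cC(\xi^\tau)$ and $|\Theta''''|\leq M^{O(\epsilon)},$ so
$|\Theta'''|\geq\delta_0/2$ for $|\tau|\leq\delta_0^2.$ The possible $\tau$
thus lie in at most three intervals, each of length at most
$C(M^{-1/4}/\delta_0)^{1/3}\leq\delta_0^3.$

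In case (B$_r$) take $\rho=\delta_{r+1}^{1/2}/H.$ If $t'\in\mathcal E'$ and
$|\tau|\leq\delta_{r+1}^{1/2},$ then $\xi_r(t')$ satisfies (B$_r$) too, and
$\xi_r(t')=\xi^\tau+O(M^{-1/2})$ by \eqref{loc4}. Near this state
$\underline y\geq M^{-K\epsilon}/2\geq\delta_{r+1},$ and the maps $\cC$ and
$\out$ are $M^{O(\epsilon)}$-Lipschitz. So $|\cC(\xi^\tau)|$ and
$\dist(\out\xi^\tau,\cK_r)$ are at most $3\delta_r\leq\delta_{r+1}^\nu.$ By
Lemma \ref{chain}, the possible $\tau$ lie in $\nu$ intervals of length
$\delta_{r+1}.$ The claim is proved.

Let $U_l$ be the $M^{-l-4}$-neighborhood of $\mathcal E'.$ By Vitali's lemma,
$\mathcal E'$ is covered by intervals $[t-\rho,t+\rho]$ as in the claim whose
middle fifths are disjoint. These fifths lie in $U_{l-10}.$ The claim
therefore gives
\[
|U_l|\leq C\delta_3^{1/2}\,|U_{l-10}|
\]
at each usable level. At the other levels $U_l\subset U_{l-10}.$ Summing over
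types,
\[
|\mathcal E|\leq C^n\bigl(C\delta_3^{1/2}\bigr)^{\eta n/200}.
\]
Since $\delta_3$ is a fixed negative power of $M,$ Theorem \ref{fold}
follows. \qed

\section{What about ergodicity?}\label{ergsec}

We prove Theorem \ref{seathm}(2), using two facts from Pesin theory
\cite{pesin}. On the set where the exponents are nonzero, the stable and
unstable laminations are absolutely continuous. And an ergodic component of
positive area with nonzero exponents is Bernoulli if all powers of the map
are ergodic on it.

Let $\mathcal G^+$ be the set of $x$ with $Tx\notin B\cup E^+_\infty(c).$ Its
points have a positive exponent, and $m(\mathcal G^+)\geq1-C\mu$ by Theorem
\ref{growth}. Lemma \ref{box}(2) applies at $Tx$ for every $j.$ A limit of
the resulting graphs is an $M^{1/2}$-Lipschitz graph through $Tx$ whose $i$th
image has diameter at most $2\rho_i$ for all $i.$ For almost every
$x\in\mathcal G^+,$ a distant image of this graph lies in a local stable
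manifold. So its preimage under $T$ is an arc of the stable manifold of $x.$
This arc is a $(C/k)$-Lipschitz graph of $z$ over $\phi,$ and it makes more
than three turns. Reversing time, we get a set $\mathcal G^-$ with
$m(\mathcal G^-)\geq1-C\mu,$ whose points have unstable arcs of the same kind
in the coordinates $(u,\psi).$

Take $y_0$ and $\delta$ from \eqref{y0}, and let $1-z_0^2\geq\delta^2.$ By
Lemma \ref{thin} for $\tilde y,$ the curve $z=z_0$ contains a point $x_*$ with
$|y(x_*)|\geq y_0.$ Near $x_*$ the pair $(z,u)$ is a chart onto a square of
side $y_0^2/C,$ in which $\phi$ and $\psi$ are $Cy_0^{-2}$-Lipschitz. Consider
the sets
\[
\mathcal G^+\cap\{|z-z_0|\leq y_0^3\},\qquad
\mathcal G^-\cap\{|u-u(x_*)|\leq y_0^3\}.
\]
Both have positive measure, since $\mu=o(y_0^3).$ In the chart, each stable
arc from the first set crosses each unstable arc from the second
transversally.

Fix $n\geq1$ and a continuous function on $\sph.$ Its forward Birkhoff
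average under $T^n$ is constant on stable arcs, its backward average is
constant on unstable arcs, and the two agree almost everywhere. By absolute
continuity, the average is almost everywhere constant on the first set; this
is Hopf's argument. For values of $z_0$ at distance at most $y_0^3$ these
sets overlap in positive measure. Hence, up to a null set,
$\mathcal G^+\cap\{1-z^2\geq\delta^2\}$ lies in one ergodic component
$\Omega_n$ of $T^n,$ and $m(\Omega_n)\geq1-C\delta^2>1/2.$ Since $T$ permutes
the components of $T^n,$ the set $\Omega_n$ is $T$-invariant, and so
$\Omega_n=\Omega_1.$ Thus $T$ is Bernoulli on $\Omega_1.$ \qed

\section{Some subanalytic geometry}\label{subsec}

We call a set or map \emph{definable} if it is globally subanalytic. This
class contains analytic maps on compact analytic manifolds, and is closed
under first order definitions. We use the following standard facts
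\cite{dm,yc}.
\begin{itemize}
\item[(O1)] In a definable family of subsets of $\reals$ the number of
components is bounded. A countable definable set is finite. Definable choice
functions exist. A definable function is $C^1$ off a definable set of smaller
dimension.
\item[(O2)] If $A\neq\emptyset$ is definable, then
$\dim(\bar A\setminus A)<\dim A.$ The $s$-neighborhood of a definable set of
positive codimension in a compact analytic manifold has volume $O(s).$
\item[(O3)] If $\vartheta:A\times(0,1)\to(0,\infty)$ is definable, there are
an integer $\nu$ and a positive definable function $\delta_*$ on $A$ such that
$\vartheta(a,\delta)>\delta^\nu$ whenever $\delta<\delta_*(a).$
\end{itemize}
Lemmas \ref{thin} and \ref{chain} remain true when $\nu$ is increased or
$\delta_*$ is decreased, so we may treat them separately.

\begin{proof}[Proof of Lemma \ref{thin}]
The first assertion holds because $\Phi$ maps no pole to a pole. The function
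$y/|Y|$ extends analytically to the compact cylinder of colatitudes and
longitudes. It does not vanish identically on any circle of the cylinder,
since $z$ is nonconstant on each nonpolar latitude and $dz\neq0$ at the
poles. So the minimum, over all arcs of angle $\delta$ in these circles, of
the maximum of $|y|/|Y|$ on the arc is a positive definable function of
$\delta.$ Apply (O3), and bound the number of components by (O1). The same
argument applies to $\tilde\Phi.$
\end{proof}

A \emph{null arc} is a nontrivial segment of an orbit of the flow $\xi^\tau$
on which $\underline y>0$ and $\cC=0.$ The map $\inn$ is constant on it.
Start from $\cK_0=[-1,1]^2\times\mathbb S^1,$ and define
\[
\cK^\circ_{r+1}=\{\inn I:\ I\text{ is a null arc and }\out I\subset\cK_r\},
\qquad\cK_{r+1}=\overline{\cK^\circ_{r+1}}.
\]
These sets are definable and decrease with $r.$

\begin{theorem}\label{rigid}
$\cK_3=\emptyset.$
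\end{theorem}
\begin{proof}
For $|u|<1$ the function $\Gamma(u,\cdot)$ is meromorphic and
$2\pi$-periodic on $\reals.$ Let $u_*$ be the height of the point where $z=1.$
If $u\neq u_*,$ then $z$ attains its maximum on the latitude at a point where
$\partial_\psi z=0\neq\partial_uz,$ and $\Gamma(u,\cdot)$ is singular there.
Define $\tilde u_*$ similarly, and consider the one-dimensional set
\[
L=\{(u,\tilde u,\alpha,\tilde\alpha)\in\cK_0:\
\alpha(u-u_*)=\tilde\alpha(\tilde u-\tilde u_*)=0\}.
\]
On a null arc $I$ we have
\begin{equation}\label{null}
\alpha\Gamma'''(u,\psi+\alpha\tau)
+\tilde\alpha\tilde\Gamma'''(\tilde u,\tilde\psi+\tilde\alpha\tau)=0,
\end{equation}
and by analytic continuation this holds for all real $\tau.$ Suppose that
$\inn I\notin L.$ Then one of the two terms has singularities, so both do, at
the same values of $\tau.$ Comparing the densities of these values shows that
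$\lambda=\tilde\alpha/\alpha$ is a nonzero rational number. By (O1),
$(\alpha,\tilde\alpha)$ takes only finitely many values on
$\cK_1^\circ\setminus L.$

\smallskip
\emph{Step 1: $\dim\cK_1\leq1.$} Otherwise, for one of these values,
$\cK_1^\circ$ contains an open set of pairs $(u,\tilde u).$ Fix $\tilde u.$
By \eqref{null}, for $u$ in an interval the functions $\Gamma'''(u,\cdot)$
are translates of a single function. So $(\Gamma''',\Gamma'''')$ maps an open
set into a curve. Its Jacobian vanishes on that set, and by analyticity
wherever it is defined.

But $dz\neq0$ at the north pole. With $r=\sqrt{1-u^2}$ and a suitable origin
of longitude, $z=z_0+b\,r\cos\psi+O(r^2)$ there, with $b\neq0.$ So for
$\sin\psi\neq0$ the function $r^2\Gamma$ is analytic in $(r,\psi)$ near
$r=0,$ where it equals $\cot\psi.$ With $\varphi=\cot''',$ the Jacobian in
$(r,\psi)$ is
\[
-2r^{-5}\bigl(\varphi\varphi''-(\varphi')^2+O(r)\bigr).
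\]
This is not identically zero, since $\varphi$ is not an exponential.

\smallskip
\emph{Step 2.} Suppose that some null arc $I$ has $\out I\subset\cK_2.$ Along
$I$ the derivatives of $z$ and $\tilde z$ are $\alpha y$ and
$\tilde\alpha\tilde y,$ and at least one of them never vanishes. So $\out I$
is an embedded curve which meets $L$ at most once. By Step 1 and (O2), the
set $\cK_2\setminus\cK_2^\circ$ is finite. After shortening $I,$ we may
therefore assume that $\out I\subset\cK_2^\circ\setminus L.$

The ratio $\lambda=\tilde\alpha_+/\alpha_+$ is then a nonzero constant on
$\out I,$ and the first two coordinates of $\out I$ describe a graph
$\tilde u=\chi(u).$ By the definition of $\out,$
\[
\chi'(u)=\frac{\tilde\alpha\tilde y}{\alpha y}
=\lambda\,\frac{\omega'(u)}{\omega'(\chi(u))}.
\]
Since the twist is monotone, it follows that
\begin{equation}\label{sign}
\lambda\chi'>0.
\end{equation}

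Each point of $\out I$ is the value of $\inn$ on a null arc which $\out$ maps
into $\cK_1.$ By (O1), we can choose these arcs so that they vary in a $C^1$
way over some interval of $u.$ This gives a $C^1$ function $b(u)$ and an open
set of pairs $(u,\psi)$ on which the map
\[
S(u,\psi)=\bigl(\chi(u),\ \lambda\psi+b(u)\bigr)
\]
has two properties. First, $\Gamma'''+\lambda\,\tilde\Gamma'''\circ S=0.$
Second, $(z,\tilde z\circ S)$ takes its values in the projection of $\cK_1$
to $[-1,1]^2.$ By Step 1 this projection has dimension at most one, so
$dz\wedge d(\tilde z\circ S)=0.$ Dividing by
$y\cdot(\tilde y\circ S),$ we get
\[
\lambda\Gamma=\chi'(u)\,\tilde\Gamma\circ S+b'(u).
\]
Differentiate three times in $\psi$ and use the first property. The result is
\[
(1+\lambda\chi')\,\Gamma'''=0.
\]
By \eqref{sign}, $\Gamma'''$ vanishes on an open set. This is impossible,
because $\Gamma(u,\cdot)$ has singularities for all $u\neq u_*.$
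\end{proof}

\begin{proof}[Proof of Lemma \ref{chain}]
Take the sets $\cK_r$ defined above. Given $r$ and $\delta,$ the orbit
segments of duration $\delta$ on which $\underline y\geq\delta$ and
$\dist(\inn,\cK_{r+1})\geq\delta$ form a compact family. By the definition of
$\cK_{r+1},$ the function $\max(|\cC|,\dist(\out,\cK_r))$ has a positive
maximum on each of them. Let $\vartheta(\delta)$ be the least of these maxima
and $1.$ It is positive and definable, so by (O3) it exceeds $\delta^\nu$ for
small $\delta.$ The set of $\tau$ in the lemma therefore contains no interval
of length $\delta.$ By (O1) it has a bounded number of components.
\end{proof}

\begin{proof}[Proof of the last assertion of Theorem \ref{seathm}]
Let $\Phi_g=Q\circ g\circ P,$ and let $L_a$ be the latitude at height $a.$ If
$\Phi_g(L_a)$ is a latitude, then by area it is $L_a$ or $L_{-a}.$ For fixed
$a,$ such $g$ lie in at most two cosets of the stabilizer of $P(L_a).$ This
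stabilizer is a proper closed subgroup of $SO(3),$ so it has dimension at
most one. Hence the $g$ for which $\Phi_g$ is not filling form a definable
set of dimension at most two.

All the constructions of this section are definable jointly in $g.$ By (O1)
and (O3), one $\nu$ serves for all filling $\Phi_g,$ with a positive definable
function $\delta_*(g).$ This function is defined and continuous off a closed
definable set $\Sigma$ of dimension at most two. By (O3) again, there is
$\nu'$ such that $\delta_*(g)\geq s^{\nu'}$ whenever $s$ is small and
$\dist(g,\Sigma)\geq s.$ The derivatives of $\Phi_g^{\pm1}$ are bounded
uniformly in $g,$ so all our other constants are uniform. Take $s$ to be a
small negative power of $k.$ Then \eqref{large} holds for all $g$ outside the
$s$-neighborhood of $\Sigma,$ which has measure $O(s)$ by (O2).
\end{proof}

\end{document}
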